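\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}

\begin{document}

\title[Dispersion Estimates]{Dispersion Estimates for the Coulomb Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every angular momentum channel, the resolvent of $H=-\Delta+q/|x|$ in $\R^d$, $d\ge3$, is governed by a discrete Laguerre operator. We use a closed form of the resolvent to write the kernel of $\exp(-\I tH)$ as a double integral with an explicit phase. For $q>0$ it follows that the $L^1\to L^\infty$ norm has the exact order $|t|^{-d/2}(1+q^2|t|)^{1/18}$. In three dimensions the rate $t^{-3/2}$, known for radial data, thus has to be replaced by $t^{-13/9}$. For the hydrogen atom ($d=3$, $q<0$) the exact order on the continuous subspace is $|t|^{-3/2}+|q|\,|t|^{-1}$.
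\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Schr\"odinger equation
\be\label{Schr}
\I\dot\psi(t,x)=H\psi(t,x),\quad (t,x)\in\R\times\R^d,\quad d\ge 3,
\ee
for the Coulomb Hamiltonian
\be\label{eq:H}
H=-\Delta+\frac{q}{|x|}
\ee
in $L^2(\R^d)$. For $q>0$ it describes the relative motion of two like charges, and for $q<0$ the hydrogen atom. We denote by $P_c$ the projection onto its continuous subspace, so that $P_c=I$ for $q>0$.

Without a potential one has, for $2\le p\le\infty$ and $1/p+1/p'=1$,
\be\label{eq:free}
\|\E^{\I t\Delta}\|_{L^{p'}\to L^p}\le C\,|t|^{-\frac d2(1-\frac2p)}.
\ee
Under suitable regularity and spectral assumptions this estimate survives short range perturbations \cite{jss,yaj}, and it is known for some potentials of critical decay \cite{bg,fffp}; see \cite{sch} for a survey. These methods do not reach below the decay $|x|^{-2}$. For slowly decaying potentials the low energy behavior in weighted $L^2$ spaces was studied in \cite{yaf,nak,fs}. For $q>0$, Mizutani \cite{miz} proved the same global Strichartz estimates as in the free case. The closest result to ours is due to Black, Toprak, Vergara and Zou \cite{btvz}: if $d=3$, $q>0$ and $f$ is \emph{radial}, then
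\be\label{eq:radial}
\|\E^{-\I tH}f\|_{L^\infty}\le C\,t^{-3/2}\|f\|_{L^1},\quad t\ge1.
\ee
To the best of our knowledge, it has remained open whether \eqref{eq:radial} holds for general data, and the order of the $L^1\to L^\infty$ norm has not been determined for either sign of $q$.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$ (and on the order of a derivative, if one is present), and $A\asymp B$ if $A\lesssim B\lesssim A$. Our main result shows that the free rate fails for every $p>2$, and identifies the true one.

\begin{theorem}\label{thm:decay}
Let $q>0$ and $2\le p\le\infty$. Then
\be\label{eq:decay}
\|\E^{-\I tH}\|_{L^{p'}\to L^p}\asymp\left(\frac{(1+q^2|t|)^{1/18}}{|t|^{d/2}}\right)^{1-\frac2p},\quad t\ne0.
\ee
In particular, for $d=3$ the $L^1\to L^\infty$ norm decays exactly like $|t|^{-13/9}$.
\end{theorem}

The upper bound rests on a formula for the kernel. For $x,y\in\R^d$ put
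\be\label{eq:ab}
a=|x|+|y|,\qquad b=\sqrt{2(|x||y|+x\cdot y)},\qquad\text{so that}\quad a^2-b^2=|x-y|^2 .
\ee
Let $j(w)$ be the mean value of $\E^{\I w\theta_1}$ over $\theta\in\Sp^{d-2}$ (for $d=3$ this is the Bessel function $J_0$), and let
\be\label{eq:sigma}
\sigma(\xi,\rho)=\int_0^\infty\frac{d\tau}{\xi+\rho\cosh\tau}.
\ee

\begin{theorem}\label{thm:explicit}
Let $q>0$ and $t>0$. Then $\E^{-\I tH}$ has the continuous kernel
\be\label{eq:explicit}
\E^{-\I tH}(x,y)=\frac{\I^{1-d}|\Sp^{d-2}|}{(2\pi)^d}\lim_{\varepsilon\downarrow0}\int_0^\infty\!\rho^{d-2}j(b\rho)\,\E^{(\I t-\varepsilon)\rho^2}\!\int_\Gamma \E^{\I(a\xi-t\xi^2-q\sigma(\xi,\rho))}d\xi\,d\rho,
\ee
where $\Gamma$ is any line $\re\xi+\im\xi=\mathrm{const}>0$, oriented by increasing $\re\xi$.
\end{theorem}

Our approach is similar in outline to that of Kostenko and Teschl \cite{kt}, who computed the $\ell^1\to\ell^\infty$ norm of the evolution group of the discrete Laguerre operator (see \cite{kkt,li} for later developments). They wrote the kernel as a Laplace transform of a product of two Laguerre polynomials, evaluated it in closed form, and applied a bound which is uniform in all parameters. This is relevant to \eqref{eq:H} because, on angular momentum $\ell$, the operator $|x|(-\Delta)$ is a multiple of the discrete Laguerre operator with parameter $\alpha=2\ell+d-2$. The Coulomb resolvent is therefore a Laplace transform, in the variable $q$, of a sum of such products. The resulting closed form is due to Hostler \cite{ho64,ho70}, and other representations of the propagator can be found in \cite{dk,bli}. What matters in \eqref{eq:explicit} is the choice of variables: the charge enters only through the convex function $\sigma$. In \cite{kt} the uniform bound comes from the unitarity of representations of $\mathrm{SU}(2)$. Here it comes from this convexity, which shows that the phase has no singularity worse than a fold.

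The same analysis gives a pointwise bound, by which the loss can only occur far from the origin.

\begin{theorem}\label{thm:pointwise}
Let $q>0$. Then, for all $t\neq0$ and $x,y\in\R^d$,
\be\label{eq:pointwise}
\big|\E^{-\I tH}(x,y)\big|\lesssim\frac{1}{|t|^{d/2}}\left(1+\min\Big\{\frac{|x||y|}{|t|},\,(q^2|t|)^{1/3}\Big\}\right)^{1/6}.
\ee
\end{theorem}

The loss is caused by a caustic. A particle sent towards the origin turns around, and orbits which start from the same point with nearby velocities focus again on the way out. At time $t$ this happens in a semiclassical regime with $h\asymp(q^2t)^{-1/3}$, and a fold costs the Airy factor $h^{-1/6}$. Losses due to caustics are familiar from waves in convex domains \cite{ilp}. We obtain the lower bound in \eqref{eq:decay} from Hagedorn's Gaussian wave packets \cite{hag}.

In the attractive case the slowest decay is produced by the threshold instead. The corresponding term of order $t^{-1}$ is known in weighted $L^2$ spaces \cite{yaf,fs}, and we show that nothing decays more slowly.

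\begin{theorem}\label{thm:hydrogen}
Let $d=3$ and $q<0$. Then
\be\label{eq:hydrogen}
\|\E^{-\I tH}P_c\|_{L^1\to L^\infty}\asymp\frac1{|t|^{3/2}}+\frac{|q|}{|t|},\quad t\ne0.
\ee
\end{theorem}

We do not determine the best constants, and we do not treat $d=2$, or $q<0$ with $d>3$.

The next section is arranged as follows. Lemma \ref{lem:resolvent} expresses the resolvent through Laguerre polynomials and leads to Theorem \ref{thm:explicit}. Lemmas \ref{lem:inner} and \ref{lem:fold} analyze the inner integral in \eqref{eq:explicit}, after which we prove Theorems \ref{thm:pointwise} and \ref{thm:decay}. The section ends with the hydrogen atom.

\section{Proof of the main results}

Recall that $H=H_q$ is self-adjoint on $W^{2,2}(\R^d)$ and that its spectrum in $[0,\infty)$ is purely absolutely continuous. For $q>0$ there is no other spectrum, and for $q<0$ there are the eigenvalues $-q^2/(2n+d-1)^2$, $n\in\N_0$. The dilation $x\mapsto\sqrt t\,x$ transforms $tH_q$ into $H_{q\sqrt t}$, and complex conjugation reverses time. All four theorems are invariant under these operations, so it suffices to prove them for $t=1$.

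The first lemma is Hostler's formula \cite{ho64,ho70}. We include a proof, which shows the role of the Laguerre operator. Put $c_d=\pi|\Sp^{d-2}|/(2\pi)^d=1/(\Gamma(d-1)|\Sp^{d-1}|)$.

\begin{lemma}\label{lem:resolvent}
Let $q\in\R$ and $\kappa>\max\{0,-q/(d-1)\}$. The kernel of $(H+\kappa^2)^{-1}$ is
\begin{align}
G(\kappa;x,y)&=\frac{c_d}{\kappa}\int_0^\infty\Big(\frac{\kappa}{\sinh s}\Big)^{d-1}j\Big(\frac{\I b\kappa}{\sinh s}\Big)\E^{-a\kappa\coth s-qs/\kappa}\,ds\label{eq:G1}\\
&=c_d\int_0^\infty\frac{\rho^{d-2}}{\xi}\,j(\I b\rho)\,\E^{-a\xi-q\sigma(\xi,\rho)}\,d\rho,\qquad \xi=\sqrt{\kappa^2+\rho^2}.\label{eq:G2}
\end{align}
\end{lemma}

\begin{proof}
Let $Y_{\ell m}$ be orthonormal spherical harmonics, $r=|x|$, and $\alpha=2\ell+d-2$. The functions
\[
\psi_{n\ell m}(x)=\Big(\frac{(2\kappa)^{d-1}n!}{\Gamma(n+\alpha+1)}\Big)^{1/2}(2\kappa r)^\ell\E^{-\kappa r}L_n^{(\alpha)}(2\kappa r)\,Y_{\ell m}(x/r)
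\]
belong to $W^{2,2}$ and form an orthonormal basis of $L^2(\R^d,dx/|x|)$. By Laguerre's differential equation,
\[
|x|(H+\kappa^2)\psi_{n\ell m}=\big(\kappa(2n+\alpha+1)+q\big)\psi_{n\ell m}.
\]
(Combined with the three-term recurrence, this says that $-2\kappa^{-1}|x|\Delta$ acts on the index $n$ as the Jacobi matrix with entries $2n+\alpha+1$ and $\sqrt{(n+1)(n+\alpha+1)}$, the discrete Laguerre operator of \cite{kt,kkt}.) Expanding $(H+\kappa^2)^{-1}f$ in this basis we obtain
\[
G=\frac1\kappa\int_0^\infty\E^{-qs/\kappa}M_s\,ds,\qquad M_s(x,y)=\sum_{n,\ell,m}\E^{-s(2n+\alpha+1)}\psi_{n\ell m}(x)\overline{\psi_{n\ell m}(y)}.
\]
By the Hille--Hardy formula \cite[(5.1.15)]{sz}, the sum over $n$ of the radial factors is
\[
\frac{\kappa}{\sinh s}(|x||y|)^{-\frac{d-2}2}\E^{-a\kappa\coth s}I_{\alpha}(Z),\qquad Z=\frac{2\kappa\sqrt{|x||y|}}{\sinh s}.
\]
Let $\vartheta$ be the angle between $x$ and $y$, and $\nu=(d-1)/2$. By the Funk--Hecke and Rodrigues formulas, the kernel $|\Sp^{d-1}|^{-1}\cos^{2k}(\vartheta/2)$ acts on $Y_{\ell m}$ with the eigenvalue $k!\,(\nu)_k/((k-\ell)!\,(2\nu)_{k+\ell})$ if $k\ge\ell$, and $0$ otherwise. Since $j(\I w)=\sum_k(w/2)^{2k}/(k!\,(\nu)_k)$, the kernel
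\[
c_d\,(Z/2)^{d-2}j\big(\I Z\cos(\vartheta/2)\big)
\]
has the eigenvalues $\sum_{k\ge\ell}(Z/2)^{2k+d-2}/((k-\ell)!\,\Gamma(k+\ell+d-1))=I_\alpha(Z)$. As $Z\cos(\vartheta/2)=b\kappa/\sinh s$, this proves \eqref{eq:G1}.

Finally, substitute $\rho=\kappa/\sinh s$. Then $\xi=\kappa\coth s$ and $|d\rho|=\rho\xi\,ds/\kappa$. Moreover, $\sigma(\xi,\rho)=s/\kappa$, because $\int_0^\infty(\cosh s+\cosh\tau)^{-1}d\tau=s/\sinh s$. This gives \eqref{eq:G2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
We begin with the heat kernel. For $z,\rho>0$ let
\[
n(z,\rho)=\frac1{\pi\I}\int_{\eta+\I\R}\E^{z\xi^2-a\xi-q\sigma(\xi,\rho)}d\xi,\qquad
h_z(x,y)=c_d\int_0^\infty\rho^{d-2}j(\I b\rho)\E^{-z\rho^2}n(z,\rho)\,d\rho.
\]
For $\re\xi>0$ we have $\re\sigma>0$, so $n$ does not depend on $\eta>0$. The choice $\eta=a/(2z)$ gives $|n|\le(\pi z)^{-1/2}\E^{-a^2/4z}$, and hence $|h_z|\le(4\pi z)^{-d/2}\E^{-|x-y|^2/4z}$. For $\mu>0$ take $\eta<\mu$ and close the contour to the right:
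\[
\int_0^\infty\E^{-\mu^2z}n(z,\rho)\,dz=\frac1{\pi\I}\int_{\eta+\I\R}\frac{\E^{-a\xi-q\sigma(\xi,\rho)}}{\mu^2-\xi^2}\,d\xi=\frac{\E^{-a\mu-q\sigma(\mu,\rho)}}{\mu}.
\]
With $\mu^2=\kappa^2+\rho^2$, Fubini's theorem and \eqref{eq:G2} yield $\int_0^\infty\E^{-\kappa^2z}h_z\,dz=G(\kappa)$. By uniqueness of the Laplace transform, $h_z$ is the kernel of $\E^{-zH}$.

Since $\sigma$ is homogeneous of degree $-1$,
\be\label{eq:heat}
h_z(x,y)=\frac{c_d}{\pi\I}\,z^{-d/2}F\big(az^{-1/2},bz^{-1/2},qz^{1/2}\big),
\ee
where
\[
F(a,b,g)=\int_0^\infty\rho^{d-2}j(\I b\rho)\E^{-\rho^2}\int_{\eta+\I\R}\E^{\xi^2-a\xi-g\sigma(\xi,\rho)}d\xi\,d\rho .
\]
If $\re\xi\ge\eta\ge|g|$ and $|\arg\rho|\le\pi/4$, then
\be\label{eq:sigmabound}
|\sigma|\le\int_0^\infty\frac{d\tau}{\eta+|\rho|\E^\tau/3}=\frac1\eta\log\Big(1+\frac{3\eta}{|\rho|}\Big),\qquad |\E^{-g\sigma}|\le1+\frac{3\eta}{|\rho|}.
\ee
As $\eta$ is arbitrary, $F$ is an entire function on $\C^3$. Test \eqref{eq:heat} against compactly supported functions. By analyticity and strong continuity, its right-hand side is the kernel of $\E^{-zH}$ for all $z\ne0$ with $\re z\ge0$.

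Now take $z=\I$ and $\eta\ge q$, put $\omega=\E^{\I\pi/4}$, and use $\omega\xi$ and $\omega\rho$ as new variables. We get
\be\label{eq:N}
\E^{-\I H}(x,y)=\frac{\I^{1-d}c_d}{\pi}\int_{\omega\R_+}\rho^{d-2}j(b\rho)\E^{\I\rho^2}N(\rho)\,d\rho,\qquad
N(\rho)=\int_\Gamma\E^{\I(a\xi-\xi^2-q\sigma(\xi,\rho))}d\xi,
\ee
where $\Gamma$ passes through $\omega\eta$. By \eqref{eq:sigmabound}, $N$ is holomorphic and $O(1+|\rho|^{-1})$ in the sector $0\le\arg\rho\le\pi/4$. We may therefore insert $\E^{-\varepsilon\rho^2}$, rotate the ray to $\R_+$, and let $\varepsilon\downarrow0$. For fixed $\rho>0$ the function $\sigma$ is bounded and holomorphic in the half-plane $\re\xi+\im\xi>0$, so all the lines $\Gamma$ in the statement give the same $N(\rho)$.
\end{proof}

We turn to the function $N(\rho)$, $\rho>0$, for arbitrary $a\ge0$ and $q>0$. Let $\phi(\xi,\rho)=a\xi-\xi^2-q\sigma(\xi,\rho)$. On $\xi\ge0$ the derivative $\partial_\xi\phi$ decreases strictly from a positive value to $-\infty$. Hence it has a unique zero $\xi_0=\xi_0(\rho)>0$, which is smooth in $\rho$. Set
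\[
\Lambda(\rho)=\phi(\xi_0(\rho),\rho),\qquad D=\xi_0(\rho)+\rho\cosh\tau .
\]
In the next two lemmas, primes denote derivatives in $\rho$, and $\int$ stands for $\int_0^\infty d\tau$. The equation for $\xi_0$ and the inequality $D\ge\xi_0$ give
\be\label{eq:crit}
2\xi_0=a+q\int D^{-2},\qquad \beta:=q\int D^{-3}\le\frac{q}{\xi_0}\int D^{-2}\le2 .
\ee
The uniformity of all subsequent estimates comes from the bound $\beta\le2$.

\begin{lemma}\label{lem:inner}
We have $N=A\E^{\I\Lambda}$, where $\Lambda'>0$ and, for all $k\in\N_0$,
\be\label{eq:symbol}
|A^{(k)}(\rho)|\lesssim\rho^{-k},\qquad|\Lambda^{(k+1)}(\rho)|\lesssim\rho^{-k}\Lambda'(\rho).
\ee
\end{lemma}

\begin{proof}
We first show by induction that
\be\label{eq:Dk}
|D^{(k)}|\lesssim\rho^{-k}D .
\ee
Differentiate the equation in \eqref{eq:crit} $k$ times and move the terms containing $\xi_0^{(k)}$ to the left. The induction hypothesis (for $k=1$, the inequality $\cosh\tau\le D/\rho$) gives
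\[
2(1+\beta)|\xi_0^{(k)}|\lesssim\rho^{-k}q\int D^{-2}\le2\rho^{-k}\xi_0,
\]
and \eqref{eq:Dk} follows. Since $\partial_\xi\phi(\xi_0,\rho)=0$, we have
\be\label{eq:L1}
\Lambda'=q\int D^{-2}\cosh\tau>0,
\ee
and \eqref{eq:Dk} implies the second estimate in \eqref{eq:symbol}.

Next choose for $\Gamma$ the line $\xi=\xi_0+\zeta$, $\zeta=(1-\I)v$, $v\in\R$. From
\[
\frac1{D+\zeta}=\frac1D-\frac{\zeta}{D^2}+\frac{\zeta^2}{D^2(D+\zeta)}
\]
and \eqref{eq:crit} we obtain
\[
A(\rho)=(1-\I)\int_\R\E^{-2v^2\Xi(\rho,v)}dv,\qquad\Xi=1+q\int\frac1{D^2(D+\zeta)} .
\]
With $u=v/D$ one has
\[
\re\frac{D}{D+\zeta}=\frac{1+u}{(1+u)^2+u^2}\ge-\frac14,\qquad|D+\zeta|\ge\frac{D}{\sqrt2}.
\]
Therefore $\re\Xi\ge1-\beta/4\ge1/2$, and $|\partial_\rho^k\Xi|\lesssim\rho^{-k}$ by \eqref{eq:Dk} and $\beta\le2$. Differentiation under the integral sign completes the proof.
\end{proof}

The remaining integral in \eqref{eq:explicit} has the phase $\rho^2+\Lambda(\rho)\pm b\rho$, which degenerates where $\Lambda''=-2$. The following lemma controls this degeneracy.

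\begin{lemma}\label{lem:fold}
We have $\Lambda''<0$. At every point where $\Lambda''\ge-3$,
\be\label{eq:fold}
|\Lambda''|\le\frac{24q}{\rho^3},\qquad\Lambda'''\gtrsim\frac{|\Lambda''|}{\rho}.
\ee
\end{lemma}

\begin{proof}
Note that $D'=\xi_0'+\cosh\tau$ and $D''=\xi_0''$. Differentiating \eqref{eq:crit} we find
\be\label{eq:xi1}
\xi_0'=-q\int D'D^{-3},\qquad\text{that is,}\quad(1+\beta)\xi_0'=-q\int D^{-3}\cosh\tau<0 .
\ee
Put $W=q\int(D')^2D^{-3}>0$. Differentiating \eqref{eq:L1} twice and using \eqref{eq:xi1} each time, we get
\[
\Lambda''=-2W-2(\xi_0')^2,\qquad\Lambda'''=6q\int(D')^3D^{-4}.
\]
By \eqref{eq:xi1} and the Cauchy--Schwarz inequality, $(\xi_0')^2\le\beta W\le2W$. Hence
\[
3(\xi_0')^2\le|\Lambda''|\le6W .
\]

Assume now that $|\Lambda''|\le3$. Then $-1\le\xi_0'<0$, and so $0\le\cosh\tau-1\le D'\le\cosh\tau$. With $\mu=\xi_0+\rho$ this gives
\[
W\le\frac q\rho\int D^{-2}\cosh\tau\le\frac q\rho\int\frac{\E^\tau}{(\xi_0+\rho\E^\tau/2)^2}\le\frac{4q}{\rho^2\mu},
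\]
which proves the first estimate. The set of those $\tau$ for which $2\mu\le\rho\cosh\tau\le4\mu$ has length at least $\log2$, and on it $D'\ge\mu/\rho$ and $D\le5\mu$. Since $D'\ge0$ for all $\tau$,
\[
\Lambda'''\ge\frac{6\log2}{625}\,\frac{q}{\rho^3\mu}\gtrsim\frac W\rho\gtrsim\frac{|\Lambda''|}{\rho}.\qedhere
\]
\end{proof}

We shall use van der Corput's lemma \cite[Ch.~VIII, \S1.2]{st}: if $\Psi$ is real and $|\Psi^{(k)}|\ge\lambda$ on an interval $J$ for $k=2$ or $k=3$, then
\be\label{eq:vdc}
\Big|\int_J\E^{\I\Psi}B\Big|\lesssim\lambda^{-1/k}\Big(\sup_J|B|+\int_J|B'|\Big).
\ee

\begin{corollary}\label{cor:vdc}
For every $l\in\R$ and every $B\in C_c^1((0,\infty))$ supported in $(0,R_*]$,
\[
\Big|\int_0^\infty\E^{\I(\rho^2+\Lambda(\rho)+l\rho)}B(\rho)\,d\rho\Big|\lesssim\big(1+\min\{R_*,q^{1/3}\}\big)^{1/3}\int_0^\infty|B'(\rho)|\,d\rho .
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:fold}, once $\Lambda''\ge-3$, the function $\Lambda''$ increases from there on. So the three sets $\{\Lambda''<-3\}$, $\{-3\le\Lambda''\le-1\}$ and $\{\Lambda''>-1\}$ are intervals. On the first and the third, the second derivative of the phase has modulus at least $1$. On the second, $\rho^3\le24q$ and $\Lambda'''\gtrsim1/\rho$. Apply \eqref{eq:vdc} on each of them.
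\end{proof}

Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For dyadic $R$ put $\chi_R(\rho)=\chi(\rho/R)-\chi(2\rho/R)$, which is supported in $[R/2,2R]$. The standard asymptotics of Bessel functions \cite[\S10.17]{dlmf} give
\be\label{eq:bessel}
j(w)=\sum_{\varsigma=\pm1}\E^{\I\varsigma w}j_\varsigma(w),\qquad|j_\varsigma^{(k)}(w)|\lesssim(1+w)^{-\frac{d-2}2-k},\quad w\ge0 .
\ee

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
Insert $N=A\E^{\I\Lambda}$ and $1=\chi(\rho)+\sum_{R\ge2}\chi_R(\rho)$ into \eqref{eq:explicit} with $t=1$. The term with $\chi(\rho)$ is $O(1)$. By \eqref{eq:bessel}, the other terms have the form
\[
\int\E^{\I\Psi}B\,d\rho,\qquad\Psi=\rho^2+\Lambda+\varsigma b\rho,\qquad B=\chi_R\,\rho^{d-2}j_\varsigma(b\rho)A\,\E^{-\varepsilon\rho^2},
\]
and $|B^{(k)}|\lesssim R^{d-2-k}(1+bR)^{-(d-2)/2}$ uniformly in $\varepsilon$.

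If $R>2b$, then $\Psi'\ge\rho+\Lambda'$ on the support of $B$, and $|\Psi^{(k+1)}|\lesssim\rho^{-k}\Psi'$ by \eqref{eq:symbol}. Each integration by parts gains $R^{-2}$. After $d$ of them the term is $O(R^{-d-1})$, so these terms add up to $O(1)$.

If $R\le2b$, then $\int|B'|\lesssim(R/b)^{(d-2)/2}$. Since $d\ge3$, the sum of these bounds over $R$ is $O(1)$. Corollary \ref{cor:vdc} with $R_*=4b$ now yields
\[
|\E^{-\I H}(x,y)|\lesssim\big(1+\min\{b,q^{1/3}\}\big)^{1/3}.
\]
As $b^2\le4|x||y|$, this is \eqref{eq:pointwise} for $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
The upper bound follows from Theorem \ref{thm:pointwise} for $p=\infty$, from unitarity for $p=2$, and from the Riesz--Thorin theorem in between.

For the lower bound we first note that
\be\label{eq:lowerfree}
\|\E^{-\I H}P_c\|_{L^{p'}\to L^p}\gtrsim1,\quad q\in\R .
\ee
Indeed, as $|y|\to\infty$, the translates $-\Delta+q/|x+y|$ converge to $-\Delta$ on $C_c^\infty$, and hence in the strong resolvent sense. Since $0$ is not an eigenvalue of $-\Delta$, the translates of $\E^{-\I H}P_c$ converge strongly to $\E^{\I\Delta}$ \cite[\S VIII.7]{rs}. Testing on Gaussians gives \eqref{eq:lowerfree}. It remains to treat large values of $q^2t$.

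Let $r(s)$ solve $\ddot r=r^{-2}$ with $r(0)=1$ and $\dot r(0)=0$. Then $r$ is even, $r\ge1$, and $\dot r\to\sqrt2$ as $s\to\infty$. The functions
\[
w=2r-3s\dot r,\qquad v=\dot r/2
\]
solve $\ddot Q=-2r^{-3}Q$ and satisfy $w\dot v-\dot wv=1$. Since $w$ is even, $w(0)=2$ and $w(s)/s\to-\sqrt2$, there is $s_0>0$ with $w(\pm s_0)=0$. From now on $|s|\le s_0$.

Let $V(x)=1/|x|$ and $X(s)=(r(s),0,\dots,0)$, and let $V_2(s,x)$ be the second order Taylor polynomial of $V$ at $X(s)$. Its Hessian is $r^{-3}\mathrm{diag}(2,-1,\dots,-1)$. For $K\ge1$ and $0<h\le K^{-6}$ put
\[
\varepsilon=Kh^{1/6}\le1,\qquad Q_1=\varepsilon^{-1}w+\I\varepsilon v .
\]
Let $Q_2=\dots=Q_d$ solve $\ddot Q=r^{-3}Q$ with $Q(0)=1$ and $\dot Q(0)=\I$. Then $\im(\overline{Q_k}\dot Q_k)=1$ for all $k$. With $\dot S=\dot r^2/2-1/r$, the Gaussian
\[
u(s,x)=\E^{\I(S+\dot r(x_1-r))/h}\prod_{k=1}^d(\pi h)^{-1/4}Q_k^{-1/2}\exp\Big(\frac{\I\dot Q_k}{2hQ_k}(x_k-X_k)^2\Big)
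\]
is an exact solution of $\I h\partial_su=(-\frac{h^2}2\Delta+V_2)u$, see \cite{hag}. It has $L^2$ norm one and width $\sqrt h\,|Q_k|$ in the direction $x_k$. Moreover,
\[
\varepsilon\lesssim|Q_1|\lesssim\varepsilon^{-1},\qquad|Q_1(\pm s_0)|\asymp\varepsilon,\qquad|Q_k|\asymp1\quad(k\ge2).
\]
For $|x|\ge1/2$ we have $|V-V_2|\lesssim|x-X|^3$. For $|x|\le1/2$ we have $|V-V_2|\lesssim|x|^{-1}$, which is locally square integrable, and $|u|\lesssim h^{-d/4-1/12}\exp(-ch^{-2/3})$ with some $c>0$. Therefore
\[
\|(V-V_2)u\|_{L^2}\lesssim(\sqrt h/\varepsilon)^3+h^2=h(K^{-3}+h).
\]
Let $U=\exp\big(-\frac{2\I s_0}{h}(-\frac{h^2}2\Delta+V)\big)$ and $u_\pm=u(\pm s_0,\cdot)$. Duhamel's formula gives $\|Uu_--u_+\|_{L^2}\lesssim K^{-3}+h$. Fix $K$ so large that this norm is at most $1/2$ for all $h\le K^{-6}$. Then $|\langle Uu_-,u_+\rangle|\ge1/2$. The product of the widths of $u_\pm$ is $\asymp h^{d/2+1/6}$, so
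\[
\|U\|_{L^{p'}\to L^p}\ge\frac{1}{2\|u_-\|_{L^{p'}}\|u_+\|_{L^{p'}}}\gtrsim\big(h^{-d/2}h^{-1/6}\big)^{1-2/p}.
\]
Finally, $U=\E^{-\I tH}$ with $t=s_0h$ and $q=2h^{-2}$. Here $q^2t=4s_0h^{-3}$ takes all sufficiently large values, and $h^{-1/6}\asymp(q^2t)^{1/18}$. By scaling, this proves the lower bound in \eqref{eq:decay}.
\end{proof}

\begin{remark}
Let $q>0$, and let $\Omega$ be any unitary operator with $\E^{-\I tH}=\Omega\E^{\I t\Delta}\Omega^*$, for instance one of Dollard's wave operators \cite{dol}. Then $\Omega$ is unbounded on $L^p$ for every $p>2$. Otherwise $\Omega^*$ would be bounded on $L^{p'}$, and $H$ would inherit \eqref{eq:free}, contrary to Theorem \ref{thm:decay}.
\end{remark}

For the rest of the paper let $d=3$ and $q=-\gamma<0$. For $0<\delta\le1$ put $T=1-\I\delta$ and $U_\delta=\E^{-\I TH}P_c$. Then $U_\delta\to\E^{-\I H}P_c$ strongly as $\delta\downarrow0$. The potential belongs to the Kato class. Hence the heat kernel $f_x=\E^{-\delta H/2}(\cdot,x)$ is a continuous function of $x$ with values in $L^2$, and $\|f_x\|_{L^1}\le2$ for small $\delta$ (see \cite{sim}). Thus $U_\delta$ has the continuous kernel
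\be\label{eq:Udelta}
U_\delta(x,y)=\langle\E^{-\I H}P_cf_y,f_x\rangle .
\ee
In the region $\xi\ge\rho>0$, definition \eqref{eq:sigma} gives
\be\label{eq:sigmader}
\sigma(\rho,\rho)=\frac1\rho,\qquad0<(-\partial_\xi)^l(-\partial_\rho)^k\sigma\le\frac{(l+k)!}{\rho^{1+l+k}},\qquad\partial_\xi^2\sigma\lesssim\xi^{-5/2}\rho^{-1/2}.
\ee

\begin{lemma}\label{lem:hydrogen}
For $x\ne y$,
\be\label{eq:Uformula}
U_\delta(x,y)=-\frac1{4\pi^2}\lim_{M\to\infty}\sum_\pm\int_0^\infty\!\!\int_\rho^\infty\chi\Big(\frac\rho M\Big)\rho J_0(b\rho)\,\E^{\I T(\rho^2-\xi^2)\pm\I(a\xi+\gamma\sigma(\xi,\rho))}d\xi\,d\rho .
\ee
\end{lemma}

\begin{proof}
With $w=1/\sinh s$, formula \eqref{eq:G1} reads
\[
G(\kappa;x,y)=\frac{\kappa}{4\pi^2}\int_0^\pi\!\!\int_0^\infty\frac{w\,\E^{\gamma s/\kappa}}{\sqrt{1+w^2}}\,\E^{-\kappa(a\sqrt{1+w^2}+bw\cos\theta)}dw\,d\theta .
\]
By analyticity it holds whenever $\re\kappa>0$ and $\gamma\re(1/\kappa)<2$. Since $a>b$, the derivative of $a\sqrt{1+w^2}+bw\cos\theta$ is at least $(a-b)/2$ for large $w$. Two integrations by parts in that region show that $G$ extends continuously to $\kappa=-\I\sqrt E$, $E>0$, locally uniformly in $x\ne y$, and that the boundary value is the limit of the smoothly truncated integrals. Substitute $\rho=\sqrt E\,w$. By Stone's formula, the spectral density of $H$ at $E$ has the kernel
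\[
\frac1\pi\im G=-\frac1{4\pi^2}\lim_{M\to\infty}\int_0^\infty\chi\Big(\frac\rho M\Big)\frac\rho\xi J_0(b\rho)\cos\big(a\xi+\gamma\sigma(\xi,\rho)\big)d\rho,\qquad\xi=\sqrt{E+\rho^2}.
\]
The truncated integrals are $O(1+\sqrt E)$ uniformly in $M$, with a constant depending on $\gamma$ and, locally uniformly, on $x\ne y$. Indeed, the integrand is bounded by $1$, and for $\rho\ge C(1+\sqrt E)$ we can integrate by parts as before. Multiply by $\E^{-\I TE}$, integrate over $E>0$, and use dominated convergence and $dE=2\xi\,d\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydrogen}]
For the upper bound we show that \eqref{eq:Uformula} is $O(1+\gamma)$, uniformly in $\delta$ and $x\ne y$. Let $R_0$ be the smallest dyadic number with $R_0^3\ge8(1+\gamma)$, and let $R_1$ be the smallest dyadic number with $R_1\ge\max\{R_0,2b\}$. For dyadic $M>R_1$ write
\[
\chi(\rho/M)=\chi(\rho/R_0)+\sum_{R_0<R\le M}\chi_R(\rho).
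\]
In the terms with $\chi_R$ we split $J_0$ according to \eqref{eq:bessel} and put $B=\chi_R\,\rho\,j_\varsigma(b\rho)$. Then $|B^{(k)}|\lesssim R^{1-k}(1+bR)^{-1/2}$.

(i) \emph{The term with $\chi(\rho/R_0)$.} By \eqref{eq:sigmader}, the phase $-\xi^2\pm(a\xi+\gamma\sigma)$ has second derivative in $\xi$ at most $-1$ for $\xi\ge C\gamma^{2/5}\rho^{-1/5}$. The factor $\E^{-\delta(\xi^2-\rho^2)}$ is monotone and at most $1$. By \eqref{eq:vdc}, the integral over $\xi$ is $O(1+\gamma^{2/5}\rho^{-1/5})$. So this term is
\[
O\big(R_0^2+\gamma^{2/5}R_0^{9/5}\big)=O(1+\gamma).
\]

(ii) \emph{The terms with $R_0<R\le R_1$.} Here $R\le4b$. Substitute $\xi=\rho+v$, $v\ge0$. Up to a function of $v$ of modulus at most $1$, the integrand is
\[
\E^{\I\lambda\rho}f(\rho,v),\qquad\lambda=\pm a+\varsigma b-2Tv,\qquad f=B\,\E^{\pm\I\gamma\sigma(\rho+v,\rho)},
\]
and $|\E^{\I\lambda\rho}|\le1$. Put $\mu=(1+\gamma/R)/R$. By \eqref{eq:sigmader}, $|\partial_\rho^kf|\lesssim(R/b)^{1/2}\mu^k$ for $k\le2$. Integrating by parts twice in $\rho$, or not at all, we bound the term by a constant times
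\[
R\Big(\frac Rb\Big)^{1/2}\int_0^\infty\min\Big\{1,\frac{\mu^2}{(\pm a+\varsigma b-2v)^2}\Big\}dv\lesssim(1+\gamma)\Big(\frac Rb\Big)^{1/2}.
\]
The sum over $R$ is $O(1+\gamma)$.

(iii) \emph{The terms with $R>R_1$.} On the support of $B$ we have $b\le\rho/2$ and $\gamma\le\rho^3/8$. By \eqref{eq:sigmader}, the function $\psi=T\rho^2+\varsigma b\rho\pm\gamma\sigma$ satisfies there
\[
\re\partial_\rho\psi\ge\rho,\qquad|\partial_\rho^k\psi|\lesssim R^{2-k}\quad(k\ge2),\qquad\gamma\,\partial_\xi^2\sigma\le1 .
\]
Let $\mathcal Df=-\partial_\rho\big(f/(\I\partial_\rho\psi)\big)$. For fixed $\xi$,
\be\label{eq:ibp}
\int_0^\xi\E^{\I\psi}B\,d\rho=\E^{\I\psi}\,\frac{B+\mathcal DB}{\I\partial_\rho\psi}\bigg|_{\rho=\xi}+\int_0^\xi\E^{\I\psi}\,\mathcal D^2B\,d\rho,
\ee
where $|\mathcal DB|\lesssim R^{-1}$ and $|\mathcal D^2B|\lesssim R^{-3}$. Each $\partial_\rho^k\sigma$ is monotone in $\xi$, so the total variation of $\mathcal D^2B$ over $\xi\in[\rho,\infty)$ is also $O(R^{-3})$.

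Multiply \eqref{eq:ibp} by $\E^{-\I T\xi^2\pm\I a\xi}$ and integrate over $\xi$. In the last term we integrate over $\xi$ first and apply \eqref{eq:vdc}, which gives $O(R^{-2})$. In the boundary term,
\[
\frac{B+\mathcal DB}{\I\partial_\rho\psi}=\frac{B}{2\I T\rho}+O\Big(\frac{b}{R(1+bR)^{1/2}}+\frac\gamma{R^3}+\frac1{R^2}\Big).
\]
The error contributes $O((b/R)^{1/2}+\gamma R^{-2}+R^{-1})$. All these errors add up to $O(1+\gamma)$. Since $\sigma(\xi,\xi)=1/\xi$, the sum of the main terms over $\varsigma$, $\pm$ and $R$ is
\[
\frac1{\I T}\int_0^\infty\big(\chi(\xi/M)-\chi(\xi/R_1)\big)J_0(b\xi)\cos(a\xi+\gamma/\xi)\,d\xi .
\]
The part with $\chi(\xi/R_1)$ is bounded by a constant times $\int_0^{2R_1}(1+b\xi)^{-1/2}d\xi\lesssim R_0$, because $R_1=R_0$ or $R_1\le4b$. The part with $\chi(\xi/M)$ is, up to the factor $1/(\I T)$, the mean over $\theta\in[0,\pi]$ of
\[
\int_0^\infty\chi(\xi/M)\cos(l\xi+\gamma/\xi)\,d\xi,\qquad l=a+b\cos\theta\ge a-b>0 .
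\]
Integration by parts shows that these integrals converge as $M\to\infty$, locally uniformly in $l>0$. By the Mehler--Sonine formula \cite[(10.9.9)]{dlmf}, $\int_0^\infty\sin(l\xi+\gamma/\xi)\,d\xi/\xi=\pi J_0(2\sqrt{l\gamma})$. Hence the limit is
\[
\pi\,\partial_lJ_0(2\sqrt{l\gamma})=-\pi\sqrt{\gamma/l}\;J_1(2\sqrt{l\gamma}),
\]
whose modulus is at most $\pi\gamma$. We have shown that $|U_\delta(x,y)|\lesssim1+\gamma$. Letting $\delta\downarrow0$ proves the upper bound in \eqref{eq:hydrogen}.

For bounded $\gamma$ the lower bound follows from \eqref{eq:lowerfree}. For large $\gamma$ we evaluate the kernel at the nucleus. Only $\ell=0$ contributes there, and the spectral density is the free one, $\sqrt E/(4\pi^2)$, multiplied by the classical Sommerfeld factor $C_0(\eta)^2=2\pi\eta/(\E^{2\pi\eta}-1)$, $\eta=-\gamma/(2\sqrt E)$ (see \cite[\S33.2]{dlmf}). Thus
\[
U_\delta(0,0)=\frac\gamma{4\pi}\int_0^\infty\E^{-\I TE}\,\Phi(E/\gamma^2)\,dE,\qquad\Phi(u)=\frac1{1-\E^{-\pi/\sqrt u}} .
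\]
Since $\Phi(0)=1$, $\Phi'(0)=0$ and $\Phi''\in L^1(\R_+)$, two integrations by parts give $U_\delta(0,0)=\gamma/(4\pi\I T)+O(1/\gamma)$. By \eqref{eq:Udelta}, $|U_\delta(0,0)|\le4\|\E^{-\I H}P_c\|_{L^1\to L^\infty}$ for small $\delta$, and the proof is complete.
\end{proof}

\end{document}
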